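\documentclass[a4paper,12pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{mainthmprec}{Main Theorem (precise version)}
\newtheorem*{maincor}{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\FP}{\mathit{FP}}
\newcommand{\Ring}{\mathcal{O}}
\newcommand{\Tree}{\mathcal{T}}
\newcommand{\Lie}{\mathfrak{s}}
\newcommand{\Y}{\mathbf{Y}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\supp}{supp}

\title{The two finiteness lengths of a solvable group}
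\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
For every $n$ we construct a solvable group of type $\FP_n$ that is not finitely presented. By a theorem of Kropholler this is impossible for $n=\infty$.

\noindent
As a consequence we determine all pairs of numbers that occur as the homological and the homotopical finiteness length of a solvable group.
\end{abstract}

A group $\Gamma$ is \emph{of type $F_n$} if there is a $K(\Gamma,1)$ with finite $n$-skeleton. It is \emph{of type $\FP_n$} if $\Z$ has a projective resolution over $\Z\Gamma$ that is finitely generated up to degree $n$. The suprema of these $n$ are the \emph{homotopical} and the \emph{homological finiteness length} of $\Gamma$. They agree if $\Gamma$ is finitely presented. In general they do not, since Bestvina and Brady \cite{BB97} found groups of type $\FP_\infty$ without a finite presentation.

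For solvable groups two theorems point in the opposite direction. Bieri and Strebel \cite{BS80} proved that metabelian groups of type $\FP_2$ are finitely presented. Kropholler \cite{Kro93} proved that solvable groups of type $\FP_\infty$ are of type $F_\infty$. This raises the question whether type $\FP_2$, or at least type $\FP_n$ for some fixed $n$, forces a solvable group to be finitely presented. The case $n=2$ is recorded as open in \cite{KM12}.

Abels's groups of triangular matrices have every finite finiteness length \cite{AB87,Bro87}, so no $\FP_n$ implies $\FP_\infty$. Witzel \cite{Wit13} modified them so as to prescribe the Bredon-finiteness length as well. We show that no $\FP_n$ even implies $F_2$.

\begin{mainthm}
For every $n\ge 2$ there is a residually finite solvable group that has homological finiteness length $n$ and is not finitely presented.
\end{mainthm}

Together with the results just quoted this gives a complete list.

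\begin{maincor}
The pairs (homological finiteness length, homotopical finiteness length) of finitely generated solvable groups are precisely $(n,n)$ for $1\le n\le\infty$ and $(n,1)$ for $2\le n<\infty$.
\end{maincor}

With field coefficients, type $\FP_2$ can be separated from finite presentability by a central quotient of one of Abels's groups, see \cite[Section~A5.2]{Str12}. Over $\Z$ a central kernel is detected by $H_2$, and we use a perfect kernel instead.

Several ideas in the proof are borrowed. Assembling a group from smaller ones follows Abels and Holz \cite{AH93}. Our system of triangular groups was suggested by the acyclicity of Volodin's space \cite{Sus81}. The filtration by pole orders goes back to work on metabelian groups \cite{Abe86,Bux97}, and we analyze it as in \cite{Bro87,BB97}.

The groups are defined in Section~\ref{sec:precise}. Section~\ref{sec:cubes} collects some homological algebra, which is applied to triangular groups in Section~\ref{sec:triangular}. Type $\FP_n$ is proved in Section~\ref{sec:fpn}, and Section~\ref{sec:notfp} rules out a finite presentation. Appendix~\ref{sec:lie} contains a computation in Lie algebra homology.

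\section{Precise form of the Main Theorem}
\label{sec:precise}

Fix $n\ge2$ and a prime $p>10n^22^n$. Put
\[
D=2np,\qquad m=(n+1)D+1,\qquad b=2n+1,\qquad I=\{1,\ldots,m\}.
\]
Let $r\equiv1 \pmod p$ be a second prime, which will be taken large.

For $\sigma\subseteq I$ let $\Tree_\sigma$ be the directed graph on $\{0,\ldots,2m\}$ that has a \emph{first} and a \emph{second arrow of color $i$} for each $i\in I$, namely
\begin{align*}
i-1\to i \quad&\text{and}\quad m+i-1\to m+i &&\text{if } i\in\sigma,\\
2m\to i \quad&\text{and}\quad m+i-1\to 0 &&\text{if } i\notin\sigma.
\end{align*}
Write $u\prec_\sigma v$ if there is a directed path of positive length from $u$ to $v$.

\begin{lem}
\label{lem:tree}
The graph $\Tree_\sigma$ is a tree whose directed paths have length at most $2|\sigma|+2$. If $\sigma\subseteq\tau\ne I$, then $u\prec_\sigma v$ implies $u\prec_\tau v$.
\end{lem}

\begin{proof}
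The graph $\Tree_I$ is a path, so let $\sigma\neq I$. Following first arrows backwards from a vertex in $[1,m]$ leads to $0$ or $2m$. So does following second arrows forwards from a vertex in $[m,2m-1]$. Starting at $m$, the first walk ends at $2m$ and the second at $0$, because $\sigma\neq I$. Hence
\begin{equation}
\label{eq:permanent}
2m\prec_\sigma v \quad (0\le v\le m),\qquad u\prec_\sigma 0\quad (m\le u\le 2m).
\end{equation}
So the graph is connected, and it is a tree since it has $2m$ edges. A directed path has at most one arrow leaving $2m$ and at most one entering $0$, which gives the bound. The last claim follows from \eqref{eq:permanent} for $\tau$.
\end{proof}

For a field $k$ consider matrices made of $b$-by-$b$ blocks over $k$, with rows and columns indexed by $0,\ldots,2m$. Let $S_\sigma(k)$ be the group of those whose diagonal blocks are the identity and whose off-diagonal block $(u,v)$ vanishes unless $u\prec_\sigma v$. For $\sigma\subseteq\tau\ne I$ there is an inclusion $S_\sigma(k)\to S_\tau(k)$.

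We define $S_\sigma(k)\to S_I(k)$ by erasing the blocks $(u,v)$ with $u>v$. To see that this is a homomorphism it suffices to take $\sigma=I\setminus\{i\}$. Then $\Tree_\sigma$ is the path
\begin{equation}
\label{eq:path}
(m+i\to\cdots\to 2m)\to(i\to\cdots\to m+i-1)\to(0\to\cdots\to i-1),
\end{equation}
and the map is the projection to the block diagonal given by the three brackets.

Thus $\sigma\mapsto S_\sigma:=S_\sigma(\F_r)$ is a functor from subsets of $I$ to finite $r$-groups. The group $T=\mu_p(\F_r)^{2m+1}$ of diagonal matrices with scalar blocks of order dividing $p$ acts on it by conjugation.

For a finite $\F_p$-vector space $V$ put $X(V)=\Hom(V,\F_p)^I$. The \emph{support} of $x\in X(V)$ is $\supp x=\{i\mid x_i\ne0\}$. Given an affine subspace $A\subseteq X(V)$ of codimension at most $2n$ and a factor $\mu_p$ of $T$, consider the functions $X(V)\to\mu_p$ that are constant on $A$ and trivial outside $A$. They form a subgroup of $T^{X(V)}$ of order $p$, which we call an \emph{axis}. Let $H(V)$ be generated by all axes and put
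\[
N_\sigma(V)=\prod_{x\in X(V)}S_{\sigma\cap\supp x},\qquad G_\sigma(V)=N_\sigma(V)\rtimes H(V).
\]
These groups are functorial in $\sigma$ and in $V$. A linear map $f\colon V\to V'$ sends $g$ to the function whose value at $x'$ is the image of $g(x'\circ f)$. This makes sense because $\supp(x'\circ f)\subseteq\supp x'$. Injective linear maps split, so they induce injections. We extend the functors to infinite $V$ by direct limits.

Finally choose distinct $a_1,\ldots,a_m\in\F_{p^m}$. Let $\Ring\subseteq\F_{p^m}(t)$ be the ring of functions on the projective line that have no poles outside the $a_i$. For $d\in\Z^m$ write $|d|=\sum d_i$, and let $\Ring_d$ be the finite space of functions in $\Ring$ whose pole order at $a_i$ is at most $d_i$ for all $i$. An element $q$ of $Q=\{q\in\Z^m\mid |q|=0\}$ acts on $\Ring$ through multiplication by $\prod(t-a_i)^{-q_i}$ and takes $\Ring_d$ to $\Ring_{d+q}$. Put
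\[
\Gamma_\sigma=G_\sigma(\Ring)\rtimes Q,\qquad \Gamma=\Gamma_I.
\]

\begin{mainthmprec}
If $r$ is sufficiently large, then $\Gamma$ is of type $\FP_n$ and is not finitely presented.
\end{mainthmprec}

\begin{rems}
\begin{enumerate}
\item The group $N_I(\Ring)$ is nilpotent and $H(\Ring)\rtimes Q$ is metabelian, so $\Gamma$ is solvable. For the least possible $p$ its derived length is $O(n)$. We do not know whether there are examples of derived length bounded independently of $n$.
\item Let $\mathfrak a$ be the ideal of functions that vanish to a given order at $\infty$. Every finite subspace of $\Ring$ injects into one of the finite rings $\Ring/\mathfrak a$. So the virtually abelian quotients $G_I(\Ring/\mathfrak a)\rtimes Q$ show that $\Gamma$ is residually finite.
\item To get the first version of the Main Theorem, take the direct product of $\Gamma$ with one of Abels's groups of finiteness length $n$. Finiteness properties pass to retracts.
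\item The reason for the definition of $\Tree_\sigma$ is as follows. Each of the following relations between elementary matrices holds in some $S_\sigma$ with $|\sigma|\le1$:
\begin{gather*}
e_{2m,i}=[e_{2m,i-1},e_{i-1,i}],\qquad e_{m+i-1,0}=[e_{m+i-1,m+i},e_{m+i,0}],\\
e_{2m,0}=[e_{2m,m},e_{m,0}].
\end{gather*}
Together they make the normal closure of $e_{2m,0}$ perfect. So they kill $e_{2m,0}$ in every solvable group, although they do not kill it in the general linear group.
\end{enumerate}
\end{rems}

The proof has three steps. First we show that, up to degree $n$, the group $\Gamma$ is homologically assembled from the $\Gamma_\sigma$ with $|\sigma|\le4n$. Then we show that these groups are of type $\FP_n$, which is where $H$ is needed. Finally we construct a finitely generated cover of $\Gamma$ in which $e_{2m,0}$ survives at the points of full support. These points do not form a $Q$-cocompact set, so finitely many relations cannot kill the kernel.

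\section{Cubes}
\label{sec:cubes}

For a finite set $\Pi$, a \emph{$\Pi$-cube} is a functor on the poset of subsets of $\Pi$. Let $C$ be a cube of non-negative chain complexes. Its total complex $\Tot C$ has $C_i(\tau)$ in degree $i+|\Pi\setminus\tau|$. We call $C$ \emph{$j$-exact} if $H_i(\Tot C)=0$ for $i\le j$. Every cube is $(-1)$-exact. Modules are regarded as complexes in degree $0$.

For $\kappa\subseteq\Pi$ the \emph{$\kappa$-faces} of $C$ are the $(\Pi\setminus\kappa)$-cubes $\tau\mapsto C(\kappa'\cup\tau)$ with $\kappa'\subseteq\kappa$. The \emph{top} $\kappa$-face is the one with $\kappa'=\kappa$. A cube is \emph{constant in direction $s$} if all maps $C(\tau)\to C(\tau\cup\{s\})$ are isomorphisms, in which case its total complex is acyclic. Filtering $\Tot C$ by faces, or by the degree $i$, gives:

\begin{obs}
\label{obs:faces}
Each of the following conditions implies that $C$ is $j$-exact.
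\begin{enumerate}
\item For some $\kappa$ the top $\kappa$-face is $j$-exact and the other $\kappa$-faces are $(j-1)$-exact.
\item For every $i\le j$ the cube $H_i(C)$ is a direct sum of cubes each of which is constant in some direction.
\item The same holds with $C_i$ in place of $H_i(C)$.
\end{enumerate}
\end{obs}

A cube of groups $(G_\tau)$ is \emph{$j$-exact} if the cube of bar complexes $C_*(G_\tau;\Z G_\Pi)$ is. The homomorphisms need not be injective. If they are, this cube can be replaced by $\Z[G_\Pi/G_\tau]$. Since the bar complexes are free over $\Z G_\Pi$, a $j$-exact cube is also $j$-exact with coefficients in any $G_\Pi$-module.

Throughout, $\F$ is the algebraic closure of a prime field $\F_\ell$. For finite groups it suffices to check $j$-exactness with coefficients $\F G_\Pi$ for all primes $\ell$. For a given $\ell$ it suffices in turn to check it for the simple $\F G_\Pi$-modules.

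\begin{lem}
\label{lem:assemble}
If $(G_\tau)$ is $n$-exact and $G_\tau$ is of type $\FP_n$ for all $\tau\ne\Pi$, then $G_\Pi$ is of type $\FP_n$.
\end{lem}

\begin{proof}
For $\tau\neq\Pi$ the complex $C(\tau)=C_*(G_\tau;\Z G_\Pi)$ is homotopy equivalent to a complex of projective $\Z G_\Pi$-modules that is finitely generated up to degree $n$. Now $\Tot C$ is the cone of a map $C'\to C(\Pi)$, where $C'$ is an iterated extension of non-negative shifts of these $C(\tau)$. So $C'$ has the same property. By assumption $H_0(C')=\Z$ and $H_i(C')=0$ for $0<i<n$.
\end{proof}

Call a $\Pi$-cube of complexes of finite-dimensional $\F$-vector spaces \emph{regular} if its restriction to the subsets of $\rho$ is $j$-exact whenever $\rho\subseteq\Pi$, $j\le n$ and $|\rho|>4j$.

\begin{lem}
\label{lem:regular}
If $C$ and $C'$ are regular $\Pi$-cubes, so is $\tau\mapsto C(\tau)\otimes C'(\tau)$. For every map $\phi\colon\Pi\to\Pi'$ the $\Pi'$-cube $\tau\mapsto C(\phi^{-1}\tau)$ is regular.
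\end{lem}

\begin{proof}
Cubes of vector spaces are modules over a finite-dimensional incidence algebra. The indecomposable projectives are the cubes $P_\kappa$ with $P_\kappa(\tau)=\F$ if $\kappa\subseteq\tau$ and $P_\kappa(\tau)=0$ otherwise. Replace $C$ by a minimal projective resolution.

Restricted to the subsets of $\rho$, the cube $P_\kappa$ has total complex $\F$ if $\kappa=\rho$ and has acyclic total complex otherwise. So the $j$th homology of the restricted total complex of $C$ counts the summands $P_\rho$ of $C_j$. Thus regularity means that for $j\le n$ all summands $P_\rho$ of $C_j$ satisfy $|\rho|\le4j$. Both claims follow, since $P_\kappa\otimes P_{\kappa'}=P_{\kappa\cup\kappa'}$ and $P_\kappa(\phi^{-1}\tau)=P_{\phi\kappa}(\tau)$.
\end{proof}

\section{Triangular groups}
\label{sec:triangular}

Let $W=W_0\oplus\cdots\oplus W_a$ be a sum of nonzero $\F_r$-vector spaces with $\dim W\le b(2m+1)$. Let $U$ be the corresponding group of block upper unitriangular matrices. For $\sigma\subseteq\{1,\ldots,a\}$ let $U_\sigma$ consist of the elements whose block $(u,v)$, $u<v$, vanishes unless $u+1,\ldots,v\in\sigma$. We call such cubes \emph{standard}, and also direct products of them, indexed by the disjoint union of the index sets.

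\begin{lem}
\label{lem:standard}
For large $r$ a standard cube of dimension $a$ is $(a-1)$-exact.
\end{lem}

\begin{proof}
By the K\"unneth formula we may assume that there is one factor. Abels and Abramenko \cite{AA93} proved that, for $r\ge2^{\dim W}$, the chambers opposite a fixed chamber in the building of $\GL(W)$ form a complex that is homotopy equivalent to a wedge of spheres of full dimension. Its links are joins of complexes of the same kind, so it is Cohen--Macaulay. Hence so are its type-selected subcomplexes \cite[Section~11]{Bjo95}.

One of these is the $(a-1)$-dimensional complex of flags of complements to the spaces $W_0\oplus\cdots\oplus W_{i-1}$, $1\le i\le a$. Its augmented chain complex, shifted up by one, is $\Tot\Z[U/U_\sigma]$.
\end{proof}

\begin{prop}
\label{prop:stalk}
Let $r$ be sufficiently large. For every $\tau\subseteq I$ and every simple $\F S_\tau$-module $E$, the $\tau$-cube $\sigma\mapsto C_*(S_\sigma;E)$ is regular.
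\end{prop}

\begin{proof}
\emph{Case 1: $\tau\ne I$.} For $\sigma_1,\sigma_2\subseteq\tau$ define a graph by using $\sigma_1$ for the first arrows and $\sigma_2$ for the second arrows. The proof of Lemma~\ref{lem:tree} applies unchanged and gives a $(\tau\sqcup\tau)$-cube of groups $S_{\sigma_1,\sigma_2}$. By Lemma~\ref{lem:regular}, applied to $\tau\sqcup\tau\to\tau$, it suffices to show that its restriction to $\rho_1\sqcup\rho_2$ is $j$-exact if $|\rho_1|+|\rho_2|>4j$.

Replacing $u$ by $2m-u$ and reversing all arrows interchanges first and second arrows. So we may assume that $|\rho_1|>2j$. Write $\rho_1=\{1,\ldots,a\}\sqcup\rho'$ with $a+1\notin\rho_1$ and $0\le a<m$. One of the two parts, call it $\lambda$, has more than $j$ elements. By Observation~\ref{obs:faces} it is enough to show that every face in which only $\sigma_1\cap\lambda$ varies is $j$-exact.

We reduce such a face to a standard cube by two operations that do not change the sets of cosets. One is dividing by a normal subgroup of the largest group that lies in the smallest group. The other is passing to the kernels of a retraction of the largest group onto a subgroup of the smallest group. We refer to block rows and block columns as rows and columns.

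Suppose that $\lambda=\{1,\ldots,a\}$. No arrow enters the set $B=\{u\mid u\preceq 2m\}$, so the rows indexed by $B$ form a normal subgroup. It does not vary, by \eqref{eq:permanent}, and we divide by it. From then on, removing $i$ from $\sigma_1$ simply deletes the arrow $i-1\to i$. No arrow leaves $\{1,\ldots,a\}$, so these columns form the kernel of a retraction onto a subgroup that does not vary. The kernels form the standard cube with blocks $\{u\notin B\mid u\preceq0\},\{1\},\ldots,\{a\}$.

Suppose that $\lambda=\rho'$. Let $m\to\cdots\to e\to0$ be the path from $m$ to $0$. No arrow enters $\{e+1,\ldots,2m\}$. Paths that leave this set do so from $2m$ or by an arrow to $0$, so its rows do not vary, and we divide by them. What remains is the cycle $0\to1\to\cdots\to e\to0$ with at least one arrow deleted. This is a disjoint union of directed paths, and the cube arises by deleting further arrows. The kernels of the block diagonal retraction onto the smallest group form a standard cube.

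\emph{Case 2: $\tau=I$ and $\ell\ne r$.} Here $C_*(S_\sigma;E)$ is naturally quasi-isomorphic to the coinvariants of $E$, so we may replace $S_\sigma$ by its image in $S_I$. By \eqref{eq:path} this image is $U_{\sigma\cup(m+\sigma)}$, where $U=S_I$. Now apply Lemmas~\ref{lem:standard} and~\ref{lem:regular}.

\emph{Case 3: $\tau=I$ and $\ell=r$.} Here $E$ is trivial. Fix $\rho\subseteq I$ and $j\le n$ with $j<|\rho|$. Let $C(k)$ be the total complex of the $\rho$-cube $C_*(S_\sigma(k);\Z)$. It suffices to show that $C(\F_r)$ is exact up to degree $j$. By Corollary~\ref{cor:local} and Observation~\ref{obs:faces} this holds for $C(k)$ whenever $k$ has characteristic $0$.

In each degree $C(k)$ has a basis that is a finite disjoint union of affine spaces over $k$. The boundary of a basis element is a signed sum of boundedly many basis elements, given by integer polynomials. Measure chains by the $\ell^1$-norm.

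We claim that for each $R$ there is an $R'$ such that, for all primes $r>R'$, every cycle in $C(\F_r)$ of degree at most $j$ and norm at most $R$ bounds a chain of norm at most $R'$. Otherwise take a counterexample for each $R'$. Their ultraproduct is a cycle over a field of characteristic $0$ and therefore bounds. By \L o\'s's theorem infinitely many of the counterexamples then have fillings of one fixed norm, a contradiction.

Now define a contraction $h$ degree by degree, choosing for each basis element $z$ a filling $h(z)$ of the cycle $z-h\partial z$. The claim keeps the norms bounded independently of $r$. Using it $j+1$ times, we obtain $h$ up to degree $j$ for all large $r$.
\end{proof}

From now on we fix an $r$ for which the proposition holds.

\begin{cor}
\label{cor:colors}
If $\rho\subseteq I$ and $|\rho|>4n$, then the cube $(\Gamma_\sigma)_{\sigma\subseteq\rho}$ is $n$-exact.
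\end{cor}

\begin{proof}
Let $V$ be finite. A simple $\F N_\rho(V)$-module is a tensor product $E=\bigotimes_xE_x$ of simple modules over the factors. The Eilenberg--Zilber map is a natural quasi-isomorphism
\[
\bigotimes_x C_*(S_{\sigma\cap\supp x};E_x)\to C_*(N_\sigma(V);E).
\]
The left side is regular by Proposition~\ref{prop:stalk} and Lemma~\ref{lem:regular}. Hence $(N_\sigma(V))_{\sigma\subseteq\rho}$ is $n$-exact, and so is the direct limit $(N_\sigma(\Ring))_{\sigma\subseteq\rho}$. By Shapiro's lemma, taking the semidirect product with the fixed group $H(\Ring)\rtimes Q$ does not change the homology in question.
\end{proof}

\section{Homological finiteness properties}
\label{sec:fpn}

Fix $\sigma\subseteq I$ with $|\sigma|\le4n$. Consider a finite vector space with a splitting $V=V_0\oplus\bigoplus_{s\in\Pi}V_s$. For $\tau\subseteq\Pi$ put $V^\tau=V_0\oplus\bigoplus_{s\in\tau}V_s$, and write $X^\tau$, $N^\tau$, $H^\tau$, $G^\tau$ for the values of $X$, $N_\sigma$, $H$, $G_\sigma$ on $V^\tau$. We omit the superscript $\Pi$. Thus $G^\tau$ consists of the functions in $G$ that depend only on the restriction of $x$ to $V^\tau$. Every face of the cube $(G^\tau)$ is again the cube of a splitting.

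\begin{prop}
\label{prop:splitting}
If $|\Pi|>(n+1)D$, then $(G^\tau)$ is $n$-exact.
\end{prop}

We first describe the cube $(H^\tau)$, and then treat the cases $\ell=r$ and $\ell\ne r$ separately.

\begin{lem}
\label{lem:axes}
There are axes $L_1,\ldots,L_e$ and sets $\kappa_a\subseteq\Pi$ with $|\kappa_a|\le D-2n$ such that each $H^\tau$ is the direct product of the $L_a$ with $\kappa_a\subseteq\tau$.
\end{lem}

\begin{proof}
The group $H^\tau$ is a product of $2m+1$ copies of the $\F_p$-span $M^\tau$ of the indicator functions of affine subspaces of codimension at most $2n$ in $X^\tau$. The projections $V\to V^\tau$ induce commuting idempotents on $M^\Pi$. They give a decomposition $M^\tau=\bigoplus_{\kappa\subseteq\tau}M_\kappa$. The indicator functions are polynomials of degree at most $2n(p-1)=D-2n$, so $M_\kappa=0$ if $|\kappa|$ exceeds this number. For each $\kappa$ choose indicator functions in $M^\kappa$ that project to a basis of $M_\kappa$. By triangularity, those chosen for the subsets of $\tau$ form a basis of $M^\tau$.
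\end{proof}

\begin{lem}
\label{lem:equal}
Let $\ell=r$, $j\le n$ and $|\Pi|>(j+1)D$. Then $C_*(G^\tau;E)$ is $j$-exact for every finite-dimensional $\F G$-module $E$.
\end{lem}

\begin{proof}
We use induction on $j$ and may assume that $E$ is simple. Then the normal $r$-subgroup $N$ acts trivially, and $H$ acts by a character $\chi^{-1}$. So $H_i(G^\tau;E)$ is the $\chi$-eigenspace of $H^\tau$ in $H_i(N^\tau;\F)$. By Observation~\ref{obs:faces} and induction it suffices to find $\kappa$ with $|\kappa|\le D$ such that these groups, for $i\le n$, are constant on the top $\kappa$-face.

For $\sigma'\subseteq\sigma$ the group $S_{\sigma'}$ has a central series with elementary abelian factors on which $T$ acts by roots $t\mapsto t_u/t_v$, where $u\prec_\sigma v$. By the Hochschild--Serre spectral sequence, each weight of $T$ on $H_i(S_{\sigma'};\F)$ with $1\le i\le n$ is a product of at least one and at most $n$ such roots. These weights are nontrivial. Indeed, let $\zeta$ generate $\mu_p$ and let $t_u=\zeta^{-l(u)}$, where $l(u)$ is the maximal length of a directed path in $\Tree_\sigma$ ending at $u$. By Lemma~\ref{lem:tree} the value of the weight at $t$ is $\zeta^c$ with $1\le c\le n(8n+2)<p$.

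A character of $T^{X^\tau}$ is a function $\mu$ from $X^\tau$ to the character group of $T$. Its \emph{atoms} are the points where it is nontrivial, and it is \emph{sparse} if it has at most $n$ atoms. By the K\"unneth formula and the previous paragraph, all weights $\mu$ of $H_i(N^\tau;\F)$ with $i\le n$ are sparse. Moreover, the projection of $N^\tau$ to the factors at the atoms of $\mu$ induces an isomorphism on $\mu$-weight spaces in these degrees.

Among $2n$ points each can be separated from the others by an affine subspace of codimension less than $2n$. So at most one sparse character $\mu^\tau$ agrees with $\chi$ on $H^\tau$. If it exists, then so does $\mu^{\tau'}$ for $\tau'\subseteq\tau$. The latter is obtained by multiplying over the fibers of $X^\tau\to X^{\tau'}$.

Suppose that $\mu^\kappa$ fails to exist for some $\kappa$ with $|\kappa|\le D$. Then the homology up to degree $n$ vanishes on the top $\kappa$-face, and we are done.

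Otherwise we claim that $\mu^\Pi$ exists. Among the $\mu^\tau$ with $|\tau|\le D$ take one with the most atoms. At most $n$ indices are needed to tell its atoms apart, so the maximum is attained at some $\tau_0$ with $|\tau_0|\le n$. If $\tau\supseteq\tau_0$ and $|\tau|\le D$, then the atoms of $\mu^\tau$ map bijectively to those of $\mu^{\tau_0}$ and carry the same values. The lifts of a given atom are compatible under restriction. Hence they are the restrictions of one point of $X$, which is determined by the lifts for the sets $\tau_0\cup\{s\}$. These points are the atoms of a sparse character that agrees with $\chi$ on every $H^{\tau_0\cup\kappa_a}$, and so on $H$. This proves the claim.

Choose $\kappa$ such that the atoms $x$ of $\mu^\Pi$ have distinct restrictions to $V^\kappa$ and such that restriction does not change the sets $\sigma\cap\supp x$. This needs at most $n+4n^2\le D$ indices. For every $\tau\supseteq\kappa$, evaluation at the atoms identifies $H_i(G^\tau;E)$ with the $\mu^\Pi$-weight space of $H_i(\prod_xS_{\sigma\cap\supp x};\F)$, where $x$ runs over the atoms. These identifications are compatible with the maps of the cube.
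\end{proof}

For $\ell\ne r$ we need a general position statement.

\begin{lem}
\label{lem:general}
Let $L_1,\ldots,L_e$ be sets with $p$ elements, and let $\Omega_1,\ldots,\Omega_c$ with $c\le n$ be nonempty subsets of $\prod L_a$. Assume that a coordinate line that meets $\Omega_i$ has at most one point outside $\Omega_i$. Let $K$ be the subcomplex of the product of the full simplices on the $L_a$ that consists of the cells all of whose vertices lie in every $\Omega_i$. Then $K$ is nonempty and $(n-1)$-acyclic.
\end{lem}

\begin{proof}
We use induction on $e$, the case $e=0$ being trivial. The projections of the $\Omega_i$ to the first $e-1$ factors satisfy the hypothesis and define a complex $K'$ to which $K$ projects. The fiber over an open cell of $K'$ is a simplex or empty. A cell of dimension at most $n$ has at most $2^n$ vertices, and each of them excludes at most $c$ elements of $L_e$. As $c2^n<p$, its fiber is nonempty. So $K$ has the homology of a subcomplex of $K'$ that contains the $n$-skeleton.
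\end{proof}

Call a subset of $H$ \emph{closed} if every coset of an axis is contained in it or meets it in at most one point. Translates and intersections of closed sets are closed. Let $E$ be a finite-dimensional right $\F N$-module, let $Z$ be closed, and let $\Y=(Y_1,\ldots,Y_c)$ be a list of closed sets. Define a cube of coinvariants by
\[
C(E,Z,\Y)(\tau)=\bigoplus_{hH^\tau}E_{hN^\tau h^{-1}},
\]
where the sum runs over the cosets that are contained in $Z$ but in none of the $Y_i$. A summand maps by the natural projection to the summand of a larger coset if that coset lies in $Z$, and to zero otherwise. For closed $Z'\subseteq Z$ there is an exact sequence
\begin{equation}
\label{eq:ses}
0\to C(E,Z,(\Y,Z'))\to C(E,Z,\Y)\to C(E,Z',\Y)\to0.
\end{equation}
For $E=\F N$, $Z=H$ and $c=0$ we get the cube $\F[G/G^\tau]$. So the next lemma completes the proof of Proposition~\ref{prop:splitting}.

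\begin{lem}
Let $\ell\ne r$, $c+j\le n$ and $|\Pi|>(j+1)D$. Then $C(E,Z,\Y)$ is $j$-exact.
\end{lem}

\begin{proof}
We use induction on $j$. A face with largest index set $\tau$ is a direct sum, over the cosets $hH^\tau$, of cubes of the same kind: twist $E$ by $h$, translate the closed sets by $h^{-1}$ and intersect them with $H^\tau$. So induction and Observation~\ref{obs:faces} give:
\begin{itemize}
\item[$(*)$] A cube of this kind with a list of length $c+1$ is $j$-exact if its top $\kappa$-face vanishes for some $\kappa$ with $|\kappa|\le D$.
\end{itemize}
Since $\F N$ is semisimple, we may assume that $E$ is simple.

\emph{Case 1: $Z\ne H$.} The sets $Z_a=\{h\mid hL_1\cdots L_a\subseteq Z\}$ are closed and decrease from $Z_0=Z$ to $Z_e=\emptyset$. If $\tau\supseteq\kappa_a$, then a coset of $H^\tau$ that lies in $Z_{a-1}$ also lies in $Z_a$. So $(*)$ applies to each $C(E,Z_{a-1},(\Y,Z_a))$, and the claim follows from \eqref{eq:ses}.

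\emph{Case 2: $Z=H$ and $E$ is nontrivial.} For $u\prec_\sigma v$ consider the subgroup of $N$ of functions whose only nonzero off-diagonal block is $(u,v)$. Among the pairs for which it acts nontrivially choose one at maximal distance in $\Tree_\sigma$. The commutators of this subgroup with $N$ act trivially, so it acts by a nontrivial character $\psi$. There are $x^0\in X$ and a $b$-by-$b$ matrix $y$ such that $\psi$ is nontrivial on the element with entry $y$ at $x^0$ and entry $0$ elsewhere.

Choose $\kappa$ with $|\kappa|\le4n$ such that restriction to $V^\kappa$ does not change $\sigma\cap\supp x^0$. Let $B$ be the set of points that agree with $x^0$ on $V^\kappa$. For $f\colon B\to\F_r$ let $z(f)\in N$ have entry $f(x)y$ at $x\in B$ and entry $0$ elsewhere. Then $z(1)\in N^\kappa$ and $hz(1)h^{-1}=z(h_u/h_v)$. The $f$ with $\psi(z(f))=1$ form a proper subspace. Put
\[
Z'=\{h\in H\mid\psi(z(h_u/h_v))=1\}.
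\]
Along a coset of an axis, parametrized by $t\in\mu_p$, the function $h_u/h_v$ has the form $f_0+t^{\pm1}f_1$. So $Z'$ is closed. All characters $X\to\mu_p$ occur as $h_u/h_v$, and they span the space of $\F_r$-valued functions. So $Z'\neq H$.

If $\tau\supseteq\kappa$ and $h\notin Z'$, then $hN^\tau h^{-1}$ contains an element that acts by a nontrivial scalar, and the coinvariants vanish. Hence $(*)$ applies to the left term of \eqref{eq:ses}. Case~1 applies to the right term.

\emph{Case 3: $Z=H$ and $E$ is trivial.} Let $K$ be the complex defined as in Lemma~\ref{lem:general} by the sets $\Omega_i=H\setminus Y_i$. Let $K^\tau$ consist of the cells whose vertices lie in a single coset of $H^\tau$. The part of $K^\tau$ that belongs to a coset is empty if the coset lies in some $Y_i$. Otherwise it is nonempty and $(n-1)$-acyclic by that lemma.

So the augmentation $C_*(K^\tau;\F)\to C(E,H,\Y)(\tau)$ is onto, and its kernel has no homology below degree $n$. It therefore suffices to show that $C_*(K^\tau;\F)$ is $j$-exact. An $i$-cell extends in the direction of at most $i$ of the $L_a$. Hence the cube of $i$-chains is a sum of cubes $P_\kappa$ with $|\kappa|\le iD$. For $i\le j$ each of these is constant in some direction.
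\end{proof}

\begin{thm}
\label{thm:fpn}
For every $\sigma\subseteq I$ the group $\Gamma_\sigma$ is of type $\FP_n$.
\end{thm}

\begin{proof}
By Corollary~\ref{cor:colors}, Lemma~\ref{lem:assemble} and induction we may assume that $|\sigma|\le4n$. Put $G_d=G_\sigma(\Ring_d)$. Consider the pairs $(d,gG_d)$ with $|d|\ge0$ and $g\in G_\sigma(\Ring)$, ordered by the componentwise order on $d$ together with inclusion of cosets. This poset is directed, so its realization $\Delta$ is contractible. The group $\Gamma_\sigma$ acts on it with finite stabilizers, and transitively on the vertices of each \emph{height} $|d|$. Every vertex has finitely many vertices below it. Hence the subcomplex $\Delta_{<m}$ spanned by the vertices of height less than $m$ is cocompact.

Let $|d|\ge m$ and $d^-=d-(1,\ldots,1)$. Over $\F_{p^m}$ the space $\Ring_{d^-}$ has dimension $|d^-|+1$, and raising a coordinate by one raises the dimension by one. Choose for each $i$ a function that appears when the $i$th coordinate of $d^-$ is raised. These functions are independent modulo $\Ring_{d^-}$, as their poles show. So the spaces $\Ring_{d'}$ with $d^-\le d'\le d$ are the spaces $V^\tau$ of a splitting indexed by $I$.

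Replacing $d'$ by $\max(d',d^-)$ deformation retracts the poset strictly below $(d,G_d)$ onto the poset of cosets in $G_d$ of the $G^\tau$, $\tau\ne I$. This is the opposite of the face poset of a complex of simplices whose augmented chain complex, shifted up by one, is $\Tot\Z[G_d/G^\tau]$. Since $m>(n+1)D$, it is $(n-1)$-acyclic by Proposition~\ref{prop:splitting}.

Thus $\Delta$ is obtained from $\Delta_{<m}$ by coning off $(n-1)$-acyclic subcomplexes, and $\Delta_{<m}$ is $(n-1)$-acyclic. A group that acts cocompactly with finite stabilizers on such a complex is of type $\FP_n$ \cite[Proposition~1.1]{Bro87}.
\end{proof}

\section{Homotopical finiteness properties}
\label{sec:notfp}

\begin{thm}
The group $\Gamma$ is not finitely presented.
\end{thm}

\begin{proof}
Let $\tilde S_I\le\GL_{b(2m+1)}(\F_r)\times S_I$ be generated by the diagonal images of the $S_\sigma$ with $\sigma\ne I$. The projection $\tilde S_I\to S_I$ is onto, because $S_I$ is generated by the blocks $(u,u+1)$. Its kernel $P$ is nontrivial, because it contains $S_\emptyset$.

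Repeat the construction of $G_I$ and $\Gamma$ with $\tilde S_I$ in place of $S_I$, keeping the other $S_\sigma$. This gives a functor $\tilde G$ and a group $\tilde\Gamma=\tilde G(\Ring)\rtimes Q$ that maps onto $\Gamma$. It is generated by the images of the $\Gamma_\sigma$ with $\sigma\ne I$, so it is finitely generated by Theorem~\ref{thm:fpn}. The kernel $K$ of $\tilde\Gamma\to\Gamma$ is the union, over finite subspaces $V\subseteq\Ring$, of the groups
\[
K(V)=\prod_{x\in X(V),\ \supp x=I}P.
\]

Suppose that $\Gamma$ is finitely presented. Then $K$ is the normal closure in $\tilde\Gamma$ of some $K(\Ring_d)$. So it is the normal closure in $\tilde G(\Ring)$ of the groups $K(\Ring_{d+q})$, $q\in Q$. We may assume that $|d|\ge0$.

For each $i$ choose a nonzero linear form $x_i\colon\Ring\to\F_p$ that vanishes on all functions whose pole order at $a_i$ is at most $|d|$. Evaluation at the restrictions of $x=(x_i)$ defines a homomorphism
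\[
\varepsilon\colon\tilde G(\Ring)\to\tilde S_I\rtimes T.
\]
It maps $K(V)$ onto $P$ if all $x_i$ are nonzero on $V$, and it kills $K(V)$ otherwise. Taking $V$ large shows that $\varepsilon(K)=P$.

On the other hand, for $q\in Q$ the coordinates of $d+q$ add up to $|d|$, so one of them is at most $|d|$. The corresponding $x_i$ vanishes on $\Ring_{d+q}$. Hence $\varepsilon$ kills every $K(\Ring_{d+q})$ and therefore kills $K$. This is a contradiction.
\end{proof}

\appendix

\section{The triangular groups in characteristic zero}
\label{sec:lie}

Let $k$ be a field of characteristic $0$. The group $S_\sigma(k)$ is nilpotent and uniquely divisible. Its Mal'cev Lie algebra over $\Q$ is
\[
\Lie_\sigma=\bigoplus_{u\prec_\sigma v}W_u\otimes W_v^*\otimes k,\qquad W_u=\Q^b.
\]
The integral homology of such a group in positive degrees is naturally isomorphic to the homology over $\Q$ of its Lie algebra, see \cite{Pic78} and \cite[Section~5]{SW92}. We grade $\Lie_\sigma$, and hence its Chevalley--Eilenberg complex $\Lambda^*\Lie_\sigma$, by the \emph{length} of the path from $u$ to $v$. The following proof uses the method of Loday--Quillen \cite{LQ84} and Tsygan, see also \cite{Goo85}.

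\begin{prop}
\label{prop:koszul}
For $j\le n$ the space $H_j(\Lie_\sigma)$ is concentrated in length $j$.
\end{prop}

\begin{proof}
The group $\mathbf L=\prod_u\GL(W_u)$ acts semisimply on $\Lambda^*\Lie_\sigma$. Every simple constituent of $H_j$ occurs in a product of $j$ modules of the form $W_u\otimes W_v^*$. So it suffices to prove the claim for the complex of coinvariants $(\Lambda^*\Lie_\sigma\otimes M)_{\mathbf L}$, where $M$ is the dual of such a product.

Let $i\le n+1$. Each summand of $\Lie_\sigma^{\otimes i}\otimes M$ has $i+j\le b$ factors of the form $W_u$. By the fundamental theorems of invariant theory, its coinvariants consist of one copy of $k^{\otimes i}$ for each way of matching the factors $W_u$ with the factors $W_u^*$.

A matching arranges the $i$ matrices into $j$ strings, possibly empty, that begin and end in $M$. There are no closed strings, because $\Tree_\sigma$ has no cycles. The strings are distinguished by their ends, so passing to $\Lambda^i$ just forgets the numbering of the matrices. Represent a matching by basis vectors and dual basis vectors, with a different index for each matched pair. Then two of the matrices commute unless they are neighbors in a string, and in that case their bracket is their product.

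Up to degree $n+1$ our complex is therefore a direct sum of tensor products of bar complexes $B(u,v)$, where
\[
B_i(u,v)=\bigoplus_{u=u_0\prec\cdots\prec u_i=v}k^{\otimes i}.
\]
The complex $B(u,u)$ is $\Q$ in degree $0$. If the path from $u$ to $v$ has length $l\ge1$, then $B(u,v)$ is, up to a shift by one, the $(l-1)$st tensor power over $k$ of the complex of bimodules $k\otimes_\Q k\to k$. Since this map is onto, $B(u,v)$ has homology only in degree $l$. The K\"unneth formula finishes the proof.
\end{proof}

\begin{cor}
\label{cor:local}
For $j\le n$ the $I$-cube $\sigma\mapsto H_j(S_\sigma(k);\Z)$ is a direct sum of cubes each of which is constant in all but at most $j$ directions.
\end{cor}

\begin{proof}
We may assume that $j\ge1$. The abelianization $\Lie_\sigma^{\mathrm{ab}}$ has one summand for each arrow of $\Tree_\sigma$. For $\sigma\subseteq\tau$ the map $\Lie_\sigma^{\mathrm{ab}}\to\Lie_\tau^{\mathrm{ab}}$ is the identity on common arrows. It is zero on the other arrows, because these become longer paths if $\tau\neq I$ and are erased if $\tau=I$.

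By Proposition~\ref{prop:koszul} the natural map $H_j(\Lie_\sigma)\to\Lambda^j\Lie_\sigma^{\mathrm{ab}}$ identifies $H_j$ with the cycles of length $j$. These decompose according to the multiset $\alpha$ of the $j$ arrows involved. The summand of $\alpha$ is zero unless all arrows of $\alpha$ belong to $\Tree_\sigma$. If they do, it does not depend on $\sigma$, since the cycle condition only involves products of two arrows of $\alpha$. So this summand is constant in every direction that is not the color of an arrow of $\alpha$.
\end{proof}

\end{document}
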